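\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Smoothness of the topological classes of geometric Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guckenheimer and Williams classified geometric Lorenz attractors by a pair of kneading sequences. We prove that the level sets of this invariant are $C^\infty$ submanifolds of codimension two, and that they form a lamination with uniform bounds on all derivatives. This holds in every $C^\infty$ family satisfying an explicit transversality condition, which can always be achieved by adding two parameters. Nothing is assumed about the recurrence of the separatrices, resonances at the saddle, or the smoothness of the stable foliation. When the saddle index varies along the leaves, we show that the lamination is nowhere transversally H\"older and that a generic leaf is nowhere analytic.
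\end{abstract}

\maketitle

\section{Introduction}

A geometric Lorenz attractor survives perturbations of the vector field, but the order in which the two unstable separatrices of its saddle visit the two wings does not. The two resulting symbolic sequences form the \emph{kneading invariant}, and we call its level sets \emph{topological classes}. The name is justified by the theorem of Guckenheimer and Williams \cite{GW} (see also \cite{ABS}, \cite{R}): in an open set of vector fields, two such attractors are equivalent by a homeomorphism close to the identity exactly when their kneading invariants agree. For this reason the attractor is said to be structurally stable of codimension two.

That codimension is topological, and it is natural to ask whether the classes are smooth submanifolds. If both separatrices are homoclinic, the class is given by two equations and one can use the implicit function theorem. But there are only countably many such classes. In general a class is given by infinitely many inequalities, and the separatrices come back arbitrarily close to the saddle. Level sets of the kneading invariant have been computed in symmetric two-parameter families, where they appear as curves \cite{BSS}, \cite{KKSS}, and a one-dimensional model is studied in \cite{MS}. We know of no earlier proof that the classes of the flows are even of class $C^1$.

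Much more is known for interval maps. Complex methods show that non-hyperbolic classes of analytic unimodal maps are analytic manifolds \cite{ALM}, and there are extensions to several critical points \cite{CvS}. Baladi and Smania \cite{BS} constructed smooth curves inside the classes of piecewise expanding unimodal maps. Grotta-Ragazzo and Smania \cite{GS} obtained a manifold structure for piecewise expanding maps whose branches are smooth up to their endpoints.

These results do not apply to Lorenz flows, for two reasons. First, the reduction to an interval map uses the stable foliation, for which only a finite smoothness, depending on the rates of contraction and expansion, is available \cite{AM}, \cite{SV}. Second, the return map has a singularity $|x|^\nu$ with $\nu<1$, and the saddle index $\nu$ varies inside a class. Differentiating twice along a recurrent separatrix therefore produces unbounded coefficients.

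Theorem~\ref{smooth} (Section~5) states that the classes are nevertheless $C^\infty$ submanifolds of codimension two, and that they form a lamination. Their tangent spaces are the common kernels of two linear functionals $J^\pm$, defined in Section~3. The only hypothesis on the family is that $J^+$ and $J^-$ are independent, and every family extends to one with this property.

Theorem~\ref{rough} (Section~6) shows that one cannot expect more. If $\nu$ varies along the leaves, the lamination is nowhere transversally H\"older and a generic leaf is nowhere analytic. This happens even for families that are affine in the parameter.

The functionals $J^\pm$ are two-dimensional versions of the functional in \cite{BS}. We also take from \cite{BS} the method of approximating a class by classes with finite singular orbits, with bounds independent of the length of these orbits. The main new step is a relative estimate: along such a class, a return of a separatrix at distance $|x|$ from the stable manifold has all its transversal parameter derivatives bounded by $C|x|^{1-\eps}$. We prove it by following the returning orbit for as long as it accompanies a separatrix, as one does in a bound period of Benedicks and Carleson \cite{BC}. Theorem~\ref{rough} rests on the doubly logarithmic escape time from a saddle loop, which Ilyashenko, Kudryashov and Schurov \cite{IKS} used to find invariants of planar bifurcations.

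Throughout, geometric Lorenz fields are defined by inequalities of Afraimovich, Bykov and Shilnikov \cite{ABS}. We do not address the verification of these inequalities for particular equations.

\section{Preliminaries}

Let $X$ be a $C^\infty$ vector field on a three-manifold, with an equilibrium $O$ whose eigenvalues satisfy
$$\mu_{ss}<\mu_s<0<\mu_u,\qquad \nu:=-\mu_s/\mu_u<1 .$$
Let $\Sigma=[-1,1]\times[-h,h]$ be a smooth rectangle transverse to $X$, with coordinates $(x,y)$. Put $\Gamma=\{x=0\}$ and $\Sigma^\sigma=\{\sigma x\ge0\}$ for $\sigma=\pm$. We call $X$ a \emph{geometric Lorenz field} if the following conditions hold.
\begin{itemize}
\item[I.] \emph{(Returns)} The points of $\Gamma$ tend to $O$ without returning to $\Sigma$. Every other point has a first return $F=(f,g)$, which lies in the interior of $\Sigma$. The unstable separatrices of $O$ first meet $\Sigma$ at interior points $P^\pm$, labelled so that $F\to P^\pm$ as $x\to0^\pm$.
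\item[II.] \emph{(Hyperbolicity)} We have $|1/f_x|\le a_1$, $|f_y|\le a_2$, $|g_x/f_x|\le a_3$ and $|g_y|\le a_4$, where the $a_i$ are positive, $a_1,a_4<1$, and $a_2a_3<(1-a_1)(1-a_4)$.
\item[III.] \emph{(Nondegeneracy)} $f_x\ge c|x|^{\nu-1}$ for some $c>0$.
\end{itemize}
When $f$ does not depend on $y$, as in the usual model, II asks for expansion in $x$ and contraction in $y$. We write $F^\sigma$ for the continuous extension of $F$ to $\Sigma^\sigma$, so that $F^\sigma(\Gamma)=P^\sigma$.

A \emph{family} is a $C^\infty$ family $X_\lambda$ of vector fields, with $\lambda$ in a ball $\Lambda\subset\R^d$ centred at $0$, such that $X_0$ is a geometric Lorenz field. We shrink $\Lambda$ when needed. We use the maximum norm on $\R^2$. The letters $C$ and $c$ denote positive constants that may change from line to line.

The next statement is a version of the expansions of Shilnikov and Deng \cite{D}. We prove it in the form that we need.

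\begin{pro}\label{form}
Let $X_\lambda$ be a family. After a change of the coordinate $x$ depending smoothly on $\lambda$, conditions I--III hold for all small $\lambda$ with uniform constants. Moreover
\begin{equation}\label{expansion}
F_\lambda(x,y)=P^\sigma(\lambda)+|x|^{\nu(\lambda)}G^\sigma(x,y,\lambda)\qquad(\sigma x>0),
\end{equation}
where $P^\sigma$ and $\nu$ are smooth and each $(x\partial_x)^i\partial_y^j\partial_\lambda^lG^\sigma$ is bounded.
\end{pro}

\begin{proof}
The local invariant manifolds of $O$ depend smoothly on $\lambda$. So $\Gamma$ continues as a curve $x=\gamma(y,\lambda)$. We straighten it by subtracting from $x$ the product of $\gamma$ and a fixed cutoff function of $x$. Condition I persists by compactness, and \eqref{expansion} needs proof only for small $x$.

Straighten the invariant manifolds near $O$, diagonalize the linear part, and divide the field by a positive function. In coordinates $(u,w)\in\R\times\R^2$ we obtain
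$$\dot u=u,\qquad \dot w=A(u,w,\lambda)w,\qquad A(0,0,\lambda)=-\diag(\nu,\nu+\kappa),\quad \kappa=\kappa(\lambda)>0 .$$
After rescaling, the chart contains $\{|u|,|w|\le1\}$, and $|w(s)|\le e^{-\nu s/2}$ along orbits in this set. The orbit of $(\sigma e^{-\tau},w_0)$ reaches $u=\sigma$ at time $\tau$. For $0\le s\le\tau$, the function $W(s)=e^{\nu s}w(s)$ satisfies
$$\dot W=-\diag(0,\kappa)W+BW,\qquad B=A(\sigma e^{s-\tau},e^{-\nu s}W,\lambda)-A(0,0,\lambda).$$
Put $\omega(s)=e^{s-\tau}+e^{-\nu s/2}$, so that $\int_0^\tau\omega\le C$. Since $B=O(\omega)$, Gronwall's inequality shows that $W$ is bounded. It follows that all partial derivatives of $B$ in $(s,\tau,W,\lambda)$ are $O(\omega)$.

Let $V$ be a partial derivative of $W$ in $(\tau,w_0,\lambda)$, and suppose that those of lower order are bounded. Then $V(0)$ is bounded and
$$\dot V=-\diag(0,\kappa)V+O(\omega)V+O(\omega)+(0,O(1)).$$
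Variation of constants gives $|V(s)|\le C+C\int_0^s\omega|V|$, so $V$ is bounded. The differential equation then bounds the derivatives involving $s$. Thus $W(\tau)$ has bounded derivatives of all orders as a function of $(\tau,w_0,\lambda)$.

The flow for a fixed time carries a point $(x,y)$ near $\Gamma$ to $(x\phi,w_0)$, where $\phi>0$ and $w_0$ are smooth in $(x,y,\lambda)$. Hence $\tau=-\log|x|-\log\phi$. The exit point $w(\tau)=|x|^\nu\phi^\nu W(\tau)$ is carried to $\Sigma$ by a smooth map taking $0$ to $P^\sigma$. This proves \eqref{expansion}.

By \eqref{expansion}, the functions $|x|^{1-\nu}\partial_xF_\lambda$ and $\partial_yF_\lambda$ converge uniformly as $\lambda\to0$, and so does $|x|^{1-\nu}$. Therefore II and III persist, with slightly different constants.
\end{proof}

We may assume that $\nu(\lambda)$ stays in a compact interval $[\nu_0,\nu_1]\subset(0,1)$. Rescaling $y$ replaces $(a_2,a_3)$ by $(\rho a_2,a_3/\rho)$. By II we can choose
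$$\frac{a_3}{1-a_4-a_2a_3}<\rho<\frac{1-a_1}{a_1a_2}.$$
After this rescaling,
$$\theta:=\max\{a_1(1+a_2),\ a_3(1+a_2)+a_4\}<1 .$$
Let $\MM$ be the set of $2\times2$ matrices with $M_{11}\ge1/a_1$, $|M_{12}|\le a_2$, $|M_{21}|\le a_3M_{11}$ and $|M_{22}|\le a_4$. It is closed and convex, and it contains all the matrices $DF_\lambda(p)$. If $M\in\MM$ and $(\bar\xi,\bar\eta)=M(\xi,\eta)$, then solving for $\xi$ and $\bar\eta$ gives
\begin{equation}\label{cross}
\max(|\xi|,|\bar\eta|)\le\theta\max(|\bar\xi|,|\eta|).
\end{equation}
Call a nonzero vector $(\xi,\eta)$ \emph{unstable} if $|\eta|\le|\xi|$. By \eqref{cross} and the inequality $a_2\le\theta M_{11}$, its image is unstable, $\bar\xi$ has the sign of $\xi$, and
\begin{equation}\label{cone}
|\bar\xi|\ge\max\{\theta^{-1},(1-\theta)M_{11}\}\,|\xi| .
\end{equation}
If $p=(x,y)$ and $p'=(x',y')$ lie in $\Sigma^\sigma$, not both on $\Gamma$, then
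\begin{equation}\label{mean}
F^\sigma(p')-F^\sigma(p)=M(p'-p),\qquad M=\int_0^1DF(p+\tau(p'-p))\,d\tau\in\MM ,
\end{equation}
and $M_{11}\ge c\max(|x|,|x'|)^{\nu-1}$.

\begin{lem}\label{follow}
Let $p=(x,y)$ with $\sigma x>0$. Suppose that the same branches $F^{s_0},\dots,F^{s_{m-1}}$ can be applied successively to $F(p)$ and to $P^\sigma$. Let $\Delta_j$ be the $j$-th image of $F(p)$ minus the $j$-th image of $P^\sigma$, and put $d_j=|\Delta_j|$. Then each $\Delta_j$ is unstable, its first coordinate has sign $\sigma$, and
$$\max(c|x|^\nu,|x|/\theta)\le d_0\le C|x|^\nu,\qquad d_{j+1}\ge d_j/\theta .$$
\end{lem}

\begin{proof}
For $j=0$, use $\Delta_0=\int_0^x\partial_xF(u,y)\,du$. Then apply \eqref{cone} and \eqref{mean}.
\end{proof}

Put $p_n^\sigma=(x_n^\sigma,y_n^\sigma)=F_\lambda^n(P^\sigma)$. These points are defined up to the first time $N^\sigma\le\infty$ at which $x_n^\sigma=0$. The \emph{itinerary} $K^\sigma(\lambda)$ is the sequence of signs of the $x^\sigma_n$. It is a \emph{word}, by which we mean either an infinite sequence of symbols $\pm$, or a finite such sequence followed by a terminal $0$.

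We write $\lambda\sim\lambda'$ if $K^\pm(\lambda)=K^\pm(\lambda')$. The equivalence classes are the \emph{topological classes}. We call $\lambda$ a \emph{butterfly} if $N^+$ and $N^-$ are both finite. We omit $\sigma$ when it is fixed.

\section{The functionals $J^+$ and $J^-$}

\subsection{Definition by a boundary value problem}

\begin{lem}\label{linear}
Let $0\le N\le\infty$. For $0\le n<N$, let $M_n\in\MM$ and let $u_n\in\R^2$ be bounded. For each $\eta_0\in\R$ there is a unique bounded sequence $\zeta_n=(\xi_n,\eta_n)$ such that
\begin{equation}\label{bvp}
\zeta_{n+1}=M_n\zeta_n+u_n\quad(0\le n<N),\qquad \xi_N=0\ \text{ if }N<\infty .
\end{equation}
It satisfies $\sup|\zeta_n|\le\max\{|\eta_0|,\ 2(1-\theta)^{-1}\sup|u_n|\}$.
\end{lem}

\begin{proof}
By \eqref{cross}, the $n$-th equation expresses $(\xi_n,\eta_{n+1})$ as an affine function of $(\xi_{n+1},\eta_n)$, with Lipschitz constant $\theta$ and constant term of norm at most $2|u_n|$. Apply the contraction principle in the supremum norm.
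\end{proof}

Fix $\lambda$, $\sigma$ and $v\in\R^d$, and let $\partial_v$ denote the parameter derivative in the direction $v$. By \eqref{expansion}, $\partial_vF$ is bounded. Let $\zeta(v)$ be the solution of \eqref{bvp} with
$$N=N^\sigma,\qquad M_n=DF_\lambda(p_n),\qquad u_n=(\partial_vF)(p_n),\qquad \eta_0=\partial_vy_0 .$$
We define
$$J^\sigma_\lambda(v)=\partial_vx_0-\xi_0(v),\qquad J_\lambda=(J_\lambda^+,J^-_\lambda)\colon\R^d\to\R^2 .$$
These linear maps are uniformly bounded. If $f$ does not depend on $y$, then
$$J^\sigma_\lambda(v)=\partial_vx_0+\sum_{n<N}\frac{(\partial_vf)(x_n)}{(f^{n+1})'(x_0)},$$
which has the form of the functional in \cite{BS}.

Suppose that $N$ is finite at $\lambda$. For this fixed $N$, the coordinate $x_N$ is a smooth function of the parameter near $\lambda$. The sequence $\partial_vp_n-\zeta_n(v)$ solves the homogeneous equation and starts at $(J^\sigma_\lambda(v),0)$. So \eqref{cone} gives
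\begin{equation}\label{loop}
\partial_vx_N=D\cdot J^\sigma_\lambda(v),\qquad\text{where $D\ge1$ does not depend on $v$.}
\end{equation}

\subsection{Continuity and transversality}

\begin{pro}\label{cont}
Fix $\sigma$.
\begin{itemize}
\item[A.] The functional $J^\sigma_\lambda$ depends continuously on $\lambda$.
\item[B.] Suppose that $\lambda_k\neq\lambda_k'$ both tend to $\lambda$, that $K^\sigma(\lambda_k)=K^\sigma(\lambda_k')$, and that $(\lambda_k'-\lambda_k)/|\lambda_k'-\lambda_k|\to v$. Then $J^\sigma_\lambda(v)=0$.
\end{itemize}
\end{pro}

\begin{proof}
For A, fix $v$, let $\lambda_k\to\lambda$, and let $\zeta^k$ be the sequence $\zeta(v)$ at $\lambda_k$. For B, put
$$\zeta_n^k=\frac{p_n(\lambda'_k)-p_n(\lambda_k)}{|\lambda_k'-\lambda_k|}.$$
In both cases $\zeta^k$ is a bounded solution of a problem \eqref{bvp} of length $N_k=N(\lambda_k)$. In case B the matrices are given by \eqref{mean}, and the $u_n^k$ are difference quotients of $F$ in the parameter. By Lemma~\ref{linear}, the $\zeta^k$ are uniformly bounded.

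Let $N=N(\lambda)$. Then $\liminf N_k\ge N$. The data $\eta_0^k$, and $M_n^k$, $u^k_n$ for each $n<N$, converge to those defining $\zeta(v)$ at $\lambda$. Suppose that $N$ is finite. If $N_k=N$, then $\xi^k_N=0$. If $N_k>N$, then $|\xi_N^k|\le C/(M^k_N)_{11}$, and this tends to $0$ because the points involved approach $\Gamma$.

By uniqueness, every pointwise limit of the $\zeta^k$ equals $\zeta(v)$. This proves A. In case B we also have $\xi_0^k\to\partial_vx_0$, so $J_\lambda^\sigma(v)=0$.
\end{proof}

We call the family \emph{transversal} if $J_0$ is onto. By continuity we may then assume that $J_\lambda$ is onto for all $\lambda\in\Lambda$.

\begin{pro}\label{extend}
Every family $X_\lambda$ extends to a family $X_{\lambda,b}$, $b\in\R^2$, such that the restriction of $J_0$ to the $b$-plane is as close to the identity as we wish. The saddle index does not depend on $b$.
\end{pro}

\begin{proof}
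Let $\chi_\pm\colon\Sigma\to[0,1]$ be smooth functions supported near $P^\pm(0)$ and equal to $1$ at these points. Put
$$\Phi_b(p)=p+(b_1\chi_+(p)+b_2\chi_-(p),0).$$
By modifying the field in thin flow boxes that end on the supports, we obtain a family with return maps $\Phi_b\circ F_\lambda$.

In the direction $b_1$, the data of \eqref{bvp} are $\eta_0=0$ and $u_n=(\chi_+(p_{n+1}),0)$. The points $P^\pm$ are distinct, and they are not in the image of $F$, since their backward orbits avoid $\Sigma$. So, as the supports shrink, the $u_n$ stay bounded and each of them tends to $0$. By the bound and the uniqueness in Lemma~\ref{linear}, $\xi_0\to0$. Hence $J_0(\partial_{b_1})\to(1,0)$. In the same way $J_0(\partial_{b_2})\to(0,1)$.
\end{proof}

\section{Bifurcations of the separatrices}

An itinerary does not depend continuously on the parameter, because a separatrix may fall on $\Gamma$ in the limit. We show that this happens simultaneously for nearby equivalent parameters.

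\begin{pro}\label{closed}
If $\Lambda$ is small enough, the relation $\sim$ is closed in $\Lambda\times\Lambda$.
\end{pro}

\begin{proof}
Say that $\lambda$ \emph{weakly realizes} a pair of words $(s^+,s^-)$ if, for each $\sigma$, there are points $p^\sigma_n$ with $p_0^\sigma=P^\sigma$ and the following properties. If $s=s_n^\sigma\ne0$, then $p_n^\sigma\in\Sigma^s$ and $p^\sigma_{n+1}=F^s_\lambda(p^\sigma_n)$. If $s^\sigma_n=0$, then $p_n^\sigma\in\Gamma$. In this situation $K^\sigma(\lambda)$ is obtained by ending $s^\sigma$ with a $0$ at the first $n$ for which $x_n^\sigma=0$.

Let $\lambda_k\sim\lambda_k'$ tend to $\lambda$ and $\lambda'$. Along a subsequence their common itineraries converge symbol by symbol. Since the $F^s$ are continuous, both $\lambda$ and $\lambda'$ weakly realize the limit pair. Denote the corresponding points by $p_i$ and $p_i'$, where $i$ ranges over the positions in both words. It is enough to prove that $x_i=0$ if and only if $x_i'=0$.

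For a nonterminal position $i$, \eqref{cross} and \eqref{mean} give
$$\max(|x_i-x_i'|,|y_{i+1}-y'_{i+1}|)\le\theta\max(|x_{i+1}-x'_{i+1}|,|y_i-y_i'|)+C|\lambda-\lambda'| .$$
(If both points lie on $\Gamma$, this is immediate.) The initial points differ by $O(|\lambda-\lambda'|)$, and $x=x'=0$ at terminal positions. Taking suprema, we get $\sup_i|p_i-p'_i|\le C|\lambda-\lambda'|$. Put $Z=\{i\colon x_i=0\}$, and suppose that $Z$ is nonempty. Then
$$D:=\sup_{i\in Z}|x_i'|\le C|\lambda-\lambda'| .$$

Let $i\in Z$ with $x_i'\ne0$, and let $\sigma$ be the symbol at $i$. Compare the word that follows position $i$ with $s^\sigma$. By Lemma~\ref{follow} at $\lambda'$, they cannot share infinitely many initial symbols. So there is a first place $m$ at which their symbols are not both $+$ or both $-$.

At $\lambda$ the two corresponding orbits start at $P^\sigma$, because $x_i=0$, and they coincide up to place $m$. Their common point at that place must lie on $\Gamma$. Thus both positions belong to $Z$. Lemma~\ref{follow} at $\lambda'$ now gives $c|x_i'|^{\nu_1}\le d_m\le2D$.

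It follows that $cD^{\nu_1}\le2D$. Since $\nu_1<1$ and $D$ is small, $D=0$. Exchanging $\lambda$ and $\lambda'$ finishes the proof.
\end{proof}

The density of homoclinic loops among Lorenz fields is classical \cite{ABS}. We need it inside the given family.

\begin{pro}\label{dense}
In a transversal family, butterflies are dense.
\end{pro}

\begin{proof}
Suppose that $N^+=\infty$ on a ball. Then each $x^+_n$ is continuous and nonzero there, so $K^+$ is constant. Proposition~\ref{cont}.B gives $J^+=0$, a contradiction. So every ball contains a parameter with $N^+<\infty$. By \eqref{loop}, it contains a connected smooth hypersurface of such parameters, tangent to $\Ker J^+$. If $N^-=\infty$ on all of this hypersurface, the same argument shows that $J^-$ vanishes on $\Ker J^+$. This contradicts transversality.
\end{proof}

\section{The lamination by topological classes}

Given a transversal family, choose a plane $E$ with $\R^d=\Ker J_0\oplus E$, and write $\lambda=(t,b)$ accordingly. For $\delta>0$ put
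$$T=\{t\in\Ker J_0\colon|t|<\delta\},\qquad B_r=\{b\in E\colon|b|<r\}.$$

\begin{thm}[Smoothness of topological classes]\label{smooth}
Let $X_\lambda$ be a transversal family and let $\delta$ be small enough. For every $\lambda_0\in T\times B_{2\delta}$, the topological class of $\lambda_0$ meets $T\times B_{3\delta}$ in the graph of a $C^\infty$ map $\beta\colon T\to B_{3\delta}$. Moreover:
\begin{itemize}
\item[A.] The tangent space to the graph at $\lambda$ is $\Ker J_\lambda$.
\item[B.] For each $k$ we have $\sup_T\|D^k\beta\|\le C_k$, where $C_k$ does not depend on $\lambda_0$.
\item[C.] For $z\in B_{2\delta}$, let $\beta_z$ be the map associated with $(0,z)$. Then $z\mapsto\beta_z$ is continuous in the $C^\infty$ topology, and $(t,z)\mapsto(t,\beta_z(t))$ is a homeomorphism onto an open neighbourhood of $0$.
\end{itemize}
\end{thm}

\begin{proof}[Proof that the class of a butterfly is a smooth graph]
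If $\delta$ is small, then $J_\lambda|_E$ has a uniformly bounded inverse on $T\times B_{3\delta}$. We may also assume that in this set
\begin{equation}\label{lip}
(t,b)\sim(t',b')\quad\Longrightarrow\quad|b-b'|\le|t-t'|/4 .
\end{equation}
Otherwise, letting $\delta\to0$ and using Proposition~\ref{cont}.B, we would find a vector in $\Ker J_0$ with nonzero component in $E$.

So the class of $\lambda_0$ meets $T\times B_{3\delta}$ in the graph of a Lipschitz map $\beta$ over a subset $T'\subset T$, and $|\beta|\le5\delta/2$. By Proposition~\ref{closed}, $T'$ is closed in $T$. If $\lambda_0$ is a butterfly, its class is locally given by $x^+_{N^+}=x^-_{N^-}=0$. By \eqref{loop} and the implicit function theorem, $T'$ is open and $\beta$ is smooth. Hence $T'=T$.
\end{proof}

\begin{proof}[Proof of the uniform bounds for butterflies]
Fix the graph $\beta$ of a butterfly class, a point $t\in T$ and a unit vector $e\in\Ker J_0$. Let $\partial$ denote differentiation along the curve
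$$s\mapsto\lambda(s)=(t+se,\beta(t+se)).$$
By polarization, it is enough to bound $\partial^k\lambda$. The constants below may depend on $k$ and on the small exponents $\eps$, $\eps'$. They do not depend on the class, on $t$, on $e$, or on the position along the separatrices.

Let $p_i=(x_i,y_i)$ range over the finitely many points $p_n^\pm$. They are smooth in $s$, and $x_i$ vanishes identically at the two terminal points.

To a nonterminal point $p_i$, with $x_i$ of sign $\sigma$, we attach the following objects. Put $q_j=F^{j+1}(p_i)$, and let $m$ be the first $j$ for which $q_j$ and $p_j^\sigma$ do not lie strictly on the same side of $\Gamma$. The integer $m$ is determined by the itineraries, so it does not depend on $s$. For $0\le j\le m$ put $\Delta_j=q_j-p_j^\sigma$ and $d_j=|\Delta_j|$, as in Lemma~\ref{follow}.

We prove by induction on $k\ge1$ that, for every small $\eps>0$ and all $i$ and $j$,
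\begin{align}
|\partial^k\lambda|+|\partial^kp_i|&\le C,\label{Ak}\\
|\partial^kx_i|&\le C|x_i|^{1-\eps},\label{Bk}\\
|\partial^k\Delta_j|&\le Cd_j|x_i|^{-\eps}.\label{Ck}
\end{align}
Assume these for the orders $1,\dots,k-1$.

We first record a consequence of the chain rule. Put $L(x)=1+|\log|x||$. Let either $H=F-P^\sigma$ and $\gamma=\nu$, or $H=DF$ and $\gamma=\nu-1$. By \eqref{expansion},
$$|\partial_x^a\partial_y^{a'}\partial_\lambda^{a''}H|\le C|x|^{\gamma-a}L(x)^{a''} .$$
Consider a curve $(x(s),y(s))$ in $\Sigma\setminus\Gamma$ that satisfies \eqref{Ak} and \eqref{Bk} for the orders less than $l$, where $l\le k$. Along it, for every $\eps'>0$,
\begin{equation}\label{chain}
\partial^l\bigl(H(x,y,\lambda)\bigr)=H_x\,\partial^lx+H_y\,\partial^ly+H_\lambda\,\partial^l\lambda+O(|x|^{\gamma-\eps'}).
\end{equation}
Indeed, each of the other terms involves only derivatives of $x$, $y$, $\lambda$ of order less than $l$. If it contains $\partial_x^a$, it also contains $a$ derivatives of $x$ as factors. By \eqref{Bk}, these cancel $|x|^{-a}$ up to an arbitrarily small power.

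\medskip\noindent\emph{Step 1: the absolute bound.}
Put $v=\partial^k\lambda$. By \eqref{chain} with $\eps'<\nu_0$, along each separatrix we have
$$\partial^kp_{n+1}=DF(p_n)\,\partial^kp_n+(\partial_vF)(p_n)+O(1),$$
together with $\partial^kp_0=\partial_vP^\sigma+O(1)$ and $\partial^kx_N=0$. Lemma~\ref{linear} gives $\partial^kp_n-\zeta_n(v)=O(1)$. The first coordinate for $n=0$ yields $J_\lambda^\sigma(v)=O(1)$. The $t$-component of $v$ is $e$ or $0$, and $J_\lambda|_E$ has a bounded inverse. So $v$ is bounded, and then $\zeta(v)$ is bounded too. This proves \eqref{Ak}.

\medskip\noindent\emph{Step 2: the equation for the differences.}
Fix $0<\eps\le\nu_0/2$ and put $\eps'=\nu_0\eps/2$. At the parameter under consideration, let
$$U=\max_i\frac{|\partial^kx_i|}{|x_i|^{1-\eps}},$$
where the maximum is over the nonterminal points. This number is finite, and our aim is to bound it. No constant below depends on $U$. Fix a nonterminal $i$, and put
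$$x=x_i,\qquad S=(1+U)|x|^{-\nu\eps}.$$

For $j<m$ we have $\Delta_{j+1}=M_j\Delta_j$, where $M_j$ is the average \eqref{mean} of $DF$ over the segment from $p_j^\sigma$ to $q_j$. Let $\hat x_\tau$, $0\le\tau\le1$, be the first coordinate along this segment, and put $r_j=\max_\tau|\hat x_\tau|$. The endpoints lie on the same side of $\Gamma$. So \eqref{cone} and Lemma~\ref{follow} give
\begin{equation}\label{rj}
d_{j+1}\ge c\,r_j^{\nu-1}d_j,\qquad r_j\ge d_j\ge c|x|^\nu .
\end{equation}
By concavity of small powers, $\hat x_\tau$ satisfies \eqref{Bk} for the orders less than $k$, and $|\partial^k\hat x_\tau|\le U|\hat x_\tau|^{1-\eps}$. Also $\int_0^1|\hat x_\tau|^{-a}d\tau\le r_j^{-a}/(1-a)$ for $0\le a<1$. Integrating \eqref{chain} for $H=DF$, and using Step~1, we obtain
$$\|\partial^lM_j\|\le Cr_j^{\nu-1-\eps'}\quad(1\le l<k),\qquad \|\partial^kM_j\|\le C(1+U)\,r_j^{\nu-1-\eps}.$$
Now apply Leibniz' rule to $M_j\Delta_j$. Using \eqref{rj}, and \eqref{Ck} for the lower orders with exponent $\eps'$, we get
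\begin{equation}\label{rec}
\partial^k\Delta_{j+1}=M_j\,\partial^k\Delta_j+O(Sd_{j+1})\qquad(0\le j<m).
\end{equation}

We also have information at both ends. Since $\Delta_0=(F-P^\sigma)(p_i)$, formula \eqref{chain} gives
\begin{equation}\label{start}
\partial^k\Delta_0=\partial_xF(p_i)\,\partial^kx+O(Sd_0).
\end{equation}
At time $m$, the two points are on opposite sides of $\Gamma$ or one of them is on $\Gamma$. So both lie within $d_m$ of $\Gamma$. As $d_m\ge c|x|^\nu$, the first coordinate of $\partial^k\Delta_m$ satisfies
\begin{equation}\label{end}
|(\partial^k\Delta_m)_1|\le2Ud_m^{1-\eps}\le CSd_m .
\end{equation}

\medskip\noindent\emph{Step 3: the relative bounds.}
Let $e_j=(\kappa_j,1)$ be the initial vector of the solution of the homogeneous problem \eqref{bvp} for $M_j,\dots,M_{m-1}$ with initial second coordinate $1$. In particular $e_m=(0,1)$. By Lemma~\ref{linear} and \eqref{cross}, we have $|\kappa_j|\le\theta$ and $M_je_j=\gamma_je_{j+1}$ with $|\gamma_j|\le\theta$.

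The unit vectors $\Delta_j/d_j$ and $e_j$ have determinant at least $1-\theta$ in absolute value. Write $\partial^k\Delta_j=\alpha_j\Delta_j+\omega_je_j$. Then \eqref{rec} and \eqref{end} become
\begin{equation}\label{split}
\alpha_{j+1}=\alpha_j+O(S),\qquad\omega_{j+1}=\gamma_j\omega_j+O(Sd_{j+1}),\qquad\alpha_m=O(S).
\end{equation}
From $2\ge d_m\ge c\theta^{-m}|x|^\nu$ we get $m+1\le CL(x)$. Therefore $|\alpha_j|\le CL(x)S$ for all $j$.

Apply the linear form $(\xi,\eta)\mapsto\xi-\kappa_0\eta$ to \eqref{start}. It vanishes on $e_0$, and its value on $\partial_xF(p_i)$ is at least $(1-\theta)f_x\ge c|x|^{\nu-1}$. Since $d_0\le C|x|^\nu$, we obtain $|\partial^kx|\le CL(x)S|x|$. That is,
$$\frac{|\partial^kx|}{|x|^{1-\eps}}\le C(1+U)\,L(x)\,|x|^{(1-\nu)\eps}.$$
Because $\nu\le\nu_1<1$, there is a uniform $\rho>0$ such that the right side is at most $(1+U)/2$ for $|x|\le\rho$. For $|x|>\rho$, the left side is bounded by Step~1. Taking the maximum over $i$ gives $U\le\max\{(1+U)/2,C\}$. So $U$ is uniformly bounded, which is \eqref{Bk}.

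Finally, \eqref{start} now gives $|\omega_0|\le CL(x)Sd_0$. Since the $d_j$ increase, \eqref{split} gives $|\omega_j|\le CL(x)Sd_j$. Hence
$$|\partial^k\Delta_j|\le CL(x)|x|^{-\nu\eps}d_j\le Cd_j|x|^{-\eps}.$$
This is \eqref{Ck}, and the induction is complete.
\end{proof}

\begin{proof}[Proof for an arbitrary class]
By Proposition~\ref{dense}, $\lambda_0$ is a limit of butterflies. By the uniform bounds, a subsequence of their graphs converges in $C^\infty$ to a graph through $\lambda_0$ that satisfies B. By Proposition~\ref{closed}, this graph lies in the class of $\lambda_0$. By \eqref{lip}, the class has no other point in $T\times B_{3\delta}$.

Proposition~\ref{cont}.B shows that the tangent spaces are contained in $\Ker J_\lambda$. The dimensions agree, so A holds.

If $z_k\to z$, then Proposition~\ref{closed} shows that every $C^\infty$ limit of the $\beta_{z_k}$ equals $\beta_z$. With B, this gives the continuity in C. Distinct values of $z$ give distinct classes by \eqref{lip}. So $(t,z)\mapsto(t,\beta_z(t))$ is continuous and injective, and invariance of domain completes the proof.
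\end{proof}

\section{Holonomy and the failure of analyticity}

We keep the notation of Theorem~\ref{smooth}, and put $\nu_z(t)=\nu(t,\beta_z(t))$. The \emph{holonomy} from $t$ to $t'$ is the homeomorphism $\beta_z(t)\mapsto\beta_z(t')$.

\begin{thm}\label{rough}
Let $X_\lambda$ be a transversal family and let $\delta$ be small enough.
\begin{itemize}
\item[A.] If $\nu_z(t)<\nu_z(t')$, then the holonomy from $t$ to $t'$ is not H\"older continuous, with any exponent, on any neighbourhood of $\beta_z(t)$.
\item[B.] Suppose that $d\nu(0)$ does not vanish identically on $\Ker J_0$. Then, for $z$ in a residual subset of $B_{2\delta}$, the map $\beta_z$ is not real analytic on any nonempty open subset of $T$.
\end{itemize}
\end{thm}

Both claims follow from the rate at which certain classes approach a butterfly.

\begin{lem}\label{rate}
Let $(0,z)$ be a butterfly. There are $z_k\to z$ and integers $n_k\to\infty$ such that, uniformly for $t$ in compact subsets of $T$,
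$$\frac1{n_k}\log\log\frac1{|\beta_{z_k}(t)-\beta_z(t)|}\longrightarrow\log\frac1{\nu_z(t)} .$$
\end{lem}

\begin{proof}
Let $N^\pm$ be the lengths associated with $(0,z)$. Near the graph of $\beta_z$, the functions $Y^\pm=x^\pm_{N^\pm}$ are smooth and the earlier symbols are constant. By \eqref{loop}, the $b$-derivative of $(Y^+,Y^-)$ is invertible on the graph. So we can choose $z_k\to z$ with $Y^+(0,z_k)=0<Y^-(0,z_k)$.

Let $t$ range over a compact set, take $k$ large, and work at the parameter $(t,\beta_{z_k}(t))$. Its itineraries are those of $(0,z_k)$, so $Y^+=0$ and $u_0:=Y^->0$. Moreover $u_0$ is uniformly comparable to $|\beta_{z_k}(t)-\beta_z(t)|$.

Let $w$ be the block formed by the symbol $+$ followed by the $N^+$ nonzero symbols of $K^+$. Let $n_k$ be the number of consecutive copies of $w$ in $K^-$, starting at position $N^-$. It does not depend on $t$. Let $u_j$ be the first coordinate of the negative separatrix after $j$ of these copies. Since the positive separatrix ends on $\Gamma$, Lemma~\ref{follow} gives
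$$u_{j+1}\ge\max(cu_j^\nu,u_j/\theta)\qquad(j<n_k).$$
In particular $n_k$ is finite.

On the other hand, $F^{N^+}$ is uniformly Lipschitz on a neighbourhood of $P^+$ of fixed size. So, for any small enough fixed $\rho$, the inequality $u_j\le\rho$ implies that $j<n_k$ and $u_{j+1}\le Cu_j^\nu$, with $C$ independent of $\rho$. Let $j_*$ be the first index with $u_{j_*}>\rho$. Then $n_k-j_*$ is bounded, and
$$\log(1/u_j)=\nu^j\log(1/u_0)+O(1)\qquad(j\le j_*),$$
with an error independent of $\rho$. Choose $\rho$ so that $\log(1/\rho)$ exceeds this error by at least $1$. Taking $j=j_*-1$ and $j=j_*$, we see that $\nu^{j_*}\log(1/u_0)$ lies between two positive constants. Hence
$$\log\log(1/u_0)=n_k\log(1/\nu)+O(1).$$
Since $u_0\to0$ and $\nu=\nu_{z_k}(t)\to\nu_z(t)$ uniformly, the lemma follows.
\end{proof}

\begin{proof}[Proof of Claim A]
The hypothesis is open in $z$. By Proposition~\ref{dense} and Theorem~\ref{smooth}.C, the values of $z$ that correspond to butterflies are dense. So we may assume that $z$ is one of them. Lemma~\ref{rate} then gives
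$$\frac{\log|\beta_{z_k}(t')-\beta_z(t')|}{\log|\beta_{z_k}(t)-\beta_z(t)|}\longrightarrow0,$$
which excludes every H\"older exponent.
\end{proof}

\begin{proof}[Proof of Claim B]
Choose a unit vector $e\in\Ker J_0$ with $d\nu(0)e>0$. The tangent spaces $\Ker J_\lambda$ vary continuously. So, if $\delta$ is small, every $\nu_z$ is strictly increasing in the direction $e$.

Take a countable collection of nondegenerate compact segments $I\subset T$ parallel to $e$, such that every nonempty open subset of $T$ contains one of them. For such a segment and an integer $R\ge1$, put
$$Z_{I,R}=\{z\colon\ \sup\nolimits_I|\partial_e^j\beta_z|\le R^{j+1}j!\ \text{ for all }j\ge0\}.$$
These sets are closed by Theorem~\ref{smooth}.C. Their union contains every $z$ for which $\beta_z$ is analytic somewhere. It is therefore enough to show that they have empty interior.

If $Z_{I,R}$ has interior, take an interior point $z$ that corresponds to a butterfly, and take $z_k$ from Lemma~\ref{rate}. Identify $I$ with a real interval. For large $k$, the maps $\phi_k=\beta_{z_k}-\beta_z$ extend holomorphically to the complex $1/(2R)$-neighbourhood of $I$, with a uniform bound. Let $I'$ be the first half of $I$ and $t'$ the last point of $I$. By the two-constants theorem, there is $a>0$ such that
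$$|\phi_k(t')|\le C\sup\nolimits_{I'}|\phi_k|^{a}\qquad\text{for all large }k.$$
But $\max_{I'}\nu_z<\nu_z(t')$. So Lemma~\ref{rate} shows that $\log|\phi_k(t')|\,/\log\sup_{I'}|\phi_k|$ tends to $0$, a contradiction.
\end{proof}

We close with two consequences. The first shows in particular that the hypothesis of Theorem~\ref{rough}.B can be met at every geometric Lorenz field.

\begin{cor}
Let $X_t$ be any one-parameter family, and let $X_{t,b}$ be an extension given by Proposition~\ref{extend}. There is a $C^\infty$ map $b(t)$, with $b(0)=0$, such that $X_{t,b(t)}$ has the kneading invariant of $X_0$ and the saddle index of $X_t$ for all small $t$. We have $b'(0)=0$ if and only if $J_0(\partial_t)=0$. If $\nu'(0)\neq0$, then Theorem~\ref{rough}.B applies to $X_{t,b}$.
\end{cor}

\begin{proof}
The extended family is transversal. By Theorem~\ref{smooth}, the class of $0$ is a smooth curve tangent to $\Ker J_0$. This line is transverse to the $b$-plane, and $\nu$ does not depend on $b$.
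\end{proof}

Both $J_0$ and $d\nu(0)$ are determined by the first derivative of the family at $0$. So Theorem~\ref{rough}.B also applies to the family obtained by linearizing $X_{t,b}$ in $(t,b)$, which is affine in the parameter.

\begin{cor}[Symmetric families]
Suppose that $F_\lambda(-p)=-F_\lambda(p)$ for all $\lambda$ and $p$, and that $J_0^+\ne0$. Then the topological classes near $0$ form a lamination by $C^\infty$ hypersurfaces.
\end{cor}

\begin{proof}
In the proof of Proposition~\ref{extend}, take $\chi_-(p)=\chi_+(-p)$ and $b_1=b_2=a$. By symmetry $J_0^-=-J_0^+$ on the original parameter space, while $J_0^\pm(\partial_a)$ are both close to $1$. So the extended family is transversal, and $\Ker J_0\subset\{a=0\}$. Apply Theorem~\ref{smooth}, with $E$ spanned by $\partial_a$ and a vector in $\{a=0\}$.

We have $F_{\lambda,-a}(-p)=-F_{\lambda,a}(p)$. Hence the class of a parameter $(\lambda,0)$ is invariant under $a\mapsto-a$. This reflection preserves $t$, and the class is a graph over $T$. So the class is contained in $\{a=0\}$.
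\end{proof}

\end{document}
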